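\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\on}{\operatorname}
\newcommand{\Fr}{\on{Fr}}
\newcommand{\dlog}{\on{dlog}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\Ca}{\mathsf{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\hig}{\mathcal{H}iggs^{\mathrm{ss}}}
\newcommand{\con}{\mathcal{C}onn^{\mathrm{ss}}}

\title[Non-abelian Hodge correspondence in rank two]{Non-abelian Hodge correspondence in rank two on liftable varieties of any dimension in positive characteristic}
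\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety of any dimension in characteristic $p\geq 11$ that lifts modulo $p^2$. Over every point of the Hitchin base, we construct an equivalence between semistable rank two Higgs bundles and semistable rank two flat connections with vanishing Chern classes. No nilpotence is assumed, and the bound on $p$ does not depend on $X$. We also show that the condition on Chern classes cannot be dropped, however large $p$ is. For every odd $p$, there is a surface that lifts to the Witt vectors and carries a stable rank two Higgs bundle whose characteristic polynomial is not that of any $p$-curvature, although its spectral cover is Lagrangian.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Non-abelian Hodge correspondence in characteristic zero}
On a complex projective manifold, Simpson's theorem \cite{Sim} identifies flat connections with semistable Higgs bundles with vanishing Chern classes. The rank two objects were analyzed by Corlette and Simpson \cite{CS}. On a smooth proper $p$-adic variety, Heuer \cite{Heu} identified pro-\'etale vector bundles with arbitrary Higgs bundles. These results hold in every dimension and over the whole Hitchin base.

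\subsection{Non-abelian Hodge correspondence in positive characteristic}
Let $k$ be an algebraically closed field of characteristic $p>0$. Two kinds of correspondence are known over $k$. That of Ogus and Vologodsky \cite{OV} applies to every smooth variety that lifts to $W_2(k)$, but only to nilpotent objects. That of Groechenig \cite{Gro} and Chen--Zhu \cite{CZ} has no nilpotence condition, but applies only to curves. It was made compatible with semistability by de Cataldo, Groechenig and Zhang \cite{dCGZ}. Shen \cite{She} extended this to arbitrary parabolic data, and suggested that the Cartier descent underlying the extension may carry over to higher dimension.

The results for curves rest on Tsen's theorem, which splits the Azumaya algebra of differential operators \cite{BMR} on spectral curves. In higher dimension such splittings were found by Hao \cite{Hao} for abelian varieties. In the other direction, the algebra need not split on the formal neighborhood of the zero section \cite[\S4.5]{OV}. Zhang \cite{Zha}, answering a question of Petrov, showed that it fails to split on a spectral cover of degree one whenever the variety has a non-closed global one-form. Such a variety does not lift to $W_2(k)$. The natural question is therefore whether a lifting gives a correspondence without nilpotence, once $p$ is large compared with the rank.

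\subsection{Main results}
We answer this question in rank two. Let $X$ be a smooth connected projective variety of dimension $n\geq2$ over $k$, with an ample divisor $H$. We say that a bundle has \emph{vanishing Chern classes} if $c_1H^{n-1}=\on{ch}_2H^{n-2}=0$. For a point $a$ of the Hitchin base
\[
A=H^0(X,\Omega^1_X)\oplus H^0(X,\on{Sym}^2\Omega^1_X),
\]
let $\hig_a(X)$ be the category of slope semistable rank two Higgs bundles with vanishing Chern classes and characteristic polynomial $a$. Let $\con_a(X)$ be the category of slope semistable rank two flat connections with vanishing Chern classes whose $p$-curvature has characteristic polynomial $\Fr^*a$. Here $\Fr$ is the absolute Frobenius, whose use lets us omit Frobenius twists.

\begin{thm}\label{thm: main}
Assume that $p\geq 11$ and that $X$ lifts to $W_2(k)$. For every $a\in A$, there is an equivalence of categories
\[
\hig_a(X)\simeq\con_a(X)
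\]
that preserves stability.
\end{thm}

In particular, the Hitchin morphism and the de Rham--Hitchin morphism have the same image on these objects. The image of the latter is thus stable under scaling. If it is finite, then all these connections have nilpotent $p$-curvature. This may be compared with the theorem of Esnault and Groechenig \cite{EG} on rigid connections, where $p$ has to be large in terms of the variety.

For curves, for nilpotent objects, and in the $p$-adic theory, no condition on Chern classes is needed. Our second theorem shows that it is needed here.

\begin{thm}\label{thm: counter}
Let $p$ be any odd prime. There is a smooth projective surface $X$ over $k$ that lifts to a smooth projective $W(k)$-scheme, and a section $s\in H^0(X,\on{Sym}^2\Omega_X^1)$, with the following properties.
\begin{enumerate}
\item $s=\theta^2$ for a closed one-form $\theta$ on a double cover of $X$.
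\item $\lambda^2-s$ is the characteristic polynomial of a stable rank two Higgs bundle.
\item No flat connection on a nonempty open subset of $X$ has $p$-curvature with characteristic polynomial $\lambda^2-\Fr^*s$.
\end{enumerate}
The same phenomenon occurs for logarithmic Higgs bundles on a rational surface with a simple normal crossings divisor, where the pair lifts to $W(k)$.
\end{thm}

The obstruction lives at the generic point. So no choice of parabolic weights and residues extends the correspondence of \cite{She} to all parabolic Higgs bundles on liftable surfaces.

The proof of Theorem \ref{thm: main} has two main steps. We first show that vanishing of the Chern classes forces the branch divisor of the spectral cover to behave numerically like a sum of fibers (Proposition \ref{prop: nef}). This uses the idea of the Higgs--de Rham flow of Lan--Sheng--Zuo \cite{LSZ} and Langer \cite{Lan15}. We then prove a dichotomy. Either a dimension count splits the differential operators on the spectral cover, or the divisor really is contained in fibers of a morphism to a curve. In the second case we show that the morphism has no wild fibers and that the spectral data come from the curve (Proposition \ref{prop: fibration}). The surface in Theorem \ref{thm: counter} is built from a supersingular K3 surface, which is a double cover branched along negative curves.

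Theorem \ref{thm: main} is a statement over each point of $A$, and we make no claim about families. We do not know whether it holds for $p=5,7$, or in higher rank.

\subsection{Organization of the paper}
Section \ref{sec: prelim} collects the known results that we use. Section \ref{sec: spectral} describes the spectral data of semistable objects, and Section \ref{sec: fibration} studies fibrations of liftable varieties. Theorem \ref{thm: main} is proved in Section \ref{sec: main}. Theorem \ref{thm: counter} is proved in Section \ref{sec: counter}, which depends only on Section \ref{sec: prelim}.

\section{Higgs bundles and flat connections on liftable varieties}\label{sec: prelim}

Throughout, $p$ is odd and $\Omega=\Omega^1_{X/k}$. Until the end of Section \ref{sec: main}, we fix a lifting of $X$ to $W_2(k)$. For divisors we write $D\cdot D'$ for $DD'H^{n-2}$, and we often write line bundles additively.

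\subsection{The Cartier operator and the $p$-curvature}
Let $\Ca$ be the Cartier operator on closed one-forms. It is $p^{-1}$-linear and commutes with pullback. Its kernel consists of the locally exact forms, and the forms that it fixes are locally $\dlog$ of units.

The $p$-curvature $\psi\colon V\to V\otimes\Fr^*\Omega$ of a flat connection is horizontal and has commuting components. Connections with $\psi=0$ are equivalent to coherent sheaves by Cartier descent \cite[\S5]{Ka70}. For a closed form $\alpha$, we have \cite[\S7.1]{Ka72}
\begin{equation}\label{eqn: pcurv}
\psi(d+\alpha)=\Fr^*(\alpha-\Ca\alpha).
\end{equation}
If $\gamma$ is a $p^{-1}$-linear endomorphism of a finite dimensional $k$-vector space, then $1-\gamma$ is surjective with finite kernel.

\subsection{Consequences of the lifting}
For a line bundle $M$, let $H^1_{\dR}(M^p)$ be the de Rham cohomology of the canonical connection on $M^p=\Fr^*M$. By Deligne--Illusie \cite{DI}, for each open $U\subseteq X$ there is an exact sequence
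\begin{equation}\label{eqn: DI}
0\to H^1(U,M)\xrightarrow{\Fr}H^1_{\dR}(U,M^p)\xrightarrow{\Ca}H^0(U,M\otimes\Omega)\to0 .
\end{equation}
It has a $p$-linear splitting $\Phi$ that is natural in $U$ and $M$. Moreover, all global one-forms on $X$ are closed.

Langer \cite{Lan15} proved that semistable Higgs bundles on $X$ of rank at most $p$ satisfy Bogomolov's inequality. Suppose that a line bundle $M$ has a nonzero map to $\Omega$. We denote this by $M\subset\Omega$. If $M\cdot H>0$, the resulting Higgs bundle $M\oplus\cO$ is stable. Hence
\begin{equation}\label{eqn: Bog}
M\subset\Omega,\quad M\cdot H>0\quad\Longrightarrow\quad M\cdot M\leq0 .
\end{equation}

By a \emph{general surface} in $X$ we mean an intersection of $n-2$ general members of $|mH|$, where $m$ is a large multiple of $p$. It lifts to $W_2(k)$, because $\cO(mH)$ and its sections do.

\subsection{Divisors of fiber type}
\begin{defn}
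An effective divisor $B$, possibly zero, is of fiber type if $B\cdot Z=0$ for every component $Z$ of $B$.
\end{defn}

\begin{lemma}\label{lemma: leading}
Let $D$ be a connected divisor of fiber type, and let $M$ be a line bundle with $M\cdot Z=0$ for all components $Z$ of $D$. Let $g$ be a nonzero global section of $M(*D)/M$. Then there is $c>0$ such that $cD$ is integral and $g$ is a nowhere vanishing section of $M(cD)|_{cD}$.
\end{lemma}
\begin{proof}
Let $c$ be minimal such that $g$ lies in $M(\lfloor cD\rfloor)/M$. Let $D_c$ be the reduced sum of the components at which $cD$ is integral. Then $g$ has nonzero image in $M(\lfloor cD\rfloor)|_{D_c}$.

On a component $Z$ of $D_c$, this bundle has degree $-(cD-\lfloor cD\rfloor)\cdot Z\leq0$. So if $g|_Z\neq0$, then $g$ vanishes nowhere on $Z$, and $Z$ meets no component of $D$ outside $D_c$. The lemma follows by connectedness.
\end{proof}

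\section{Spectral data of semistable objects}\label{sec: spectral}

\subsection{Line bundles in the cotangent bundle}

\begin{prop}\label{prop: nef}
Assume $p\geq5$. Let $L\subset\Omega$ be a line bundle and let $B\in|2L|$ satisfy $B\cdot B\geq0$. Then $B$ is of fiber type.
\end{prop}
\begin{proof}
We may assume $B\neq0$, so that $L\cdot L=0$ by \eqref{eqn: Bog}. After restricting to a general surface, we may assume $n=2$, and it suffices to show that $L$ is nef. Degrees of line subsheaves of $\Omega$ are bounded above. So if the claim fails, we can choose a counterexample with $L\cdot H$ maximal.

Let $w\in H^0(L^{-1}\otimes\Omega)$ be the inclusion. The class $\Phi(w)$ defines an extension of flat connections
\[
0\to\cO\to V\to L^p\to0 .
\]
It does not split at the generic point, so $\cO$ is the only invariant saturated line subsheaf. The discriminant of $V$ is zero. If $V$ were strongly semistable, then $\mathcal{E}nd(V)$ would be numerically flat \cite[Proposition 5.1]{Lan11}, and its quotient $L^p$ would be nef.

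So there is a least $e\geq0$ such that $V_e=\Fr^{e*}V$ is unstable. Put $q=p^{e+1}$, and let $M\subset V_e$ be the maximal destabilizing line bundle. It is not preserved by the connection of $V_e$. For $e=0$ this was just noted, and for $e>0$ it follows from Cartier descent. The second fundamental form is thus a nonzero map
\[
\kappa\colon L'\to\Omega,\qquad L'=2M-qL,\qquad L'\cdot H>0 .
\]
Write $V_e/M=\mathcal I_Z(qL-M)$ with $Z$ finite. From $c_2(V_e)=0$ we get $L'\cdot L'=4\on{length}(Z)$. Hence $Z=\emptyset$ and $L'\cdot L'=0$, by \eqref{eqn: Bog}.

The subbundle $\cO\subset V_e$ is spanned by a horizontal section $\sigma$. Let $G$ be the divisor of its image in $V_e/M$. Then
\[
qL\sim M+G,\qquad L'\sim M-G .
\]
The section $\sigma$ trivializes $M|_G$, so $M$ is orthogonal to every component of $G$. If $g$ is a local equation of $G$, the equation $\nabla\sigma=0$ shows that the coefficients of $\kappa$ lie in the ideal generated by $g$ and its derivatives. So $\kappa$ vanishes along $G-G_{\red}$.

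Suppose first that $L\cdot L'=0$. By the Hodge index theorem, $M$ is numerically a positive multiple of $L$, and $G$ is a multiple of $L$. If $G\neq0$, then $G$ is of fiber type and $L$ is nef. If $G=0$, then $L'=qL$ is a counterexample of larger degree. Both are impossible.

Hence $M^2=-G^2=\frac q2L\cdot L'>0$. Every nonzero effective divisor supported on $G$ therefore has negative square. The divisor $\frac q2B-G\equiv M$ is orthogonal to its own negative part, which is supported on $G$. That negative part then has nonnegative square and vanishes. So $B\geq G_{\red}$.

We claim that $G\leq B$. Put $G'=\min(G,B)$ and $G''=G-G'$. Since $G''\leq G-G_{\red}$, we have $M-G'\sim L'+G''\subset\Omega$. Also $(M-G')\cdot M>0$. If $(M-G')^2$ were positive, then $M-G'$ would have positive degree, contrary to \eqref{eqn: Bog}. So $(G')^2\leq G^2$, that is, $G\cdot G''\geq\frac12(G'')^2$. Now $G''$ is the positive part of $G-B$, and $B\cdot G''=\frac2qG\cdot G''$. Thus
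\[
(G'')^2\geq(G-B)\cdot G''=\Bigl(1-\frac2q\Bigr)G\cdot G''\geq\Bigl(\frac12-\frac1q\Bigr)(G'')^2 .
\]
This gives $(G'')^2\geq0$, so $G''=0$ as claimed.

We have $G\neq B$ because $G^2<0$. As $q\geq5$, the divisor $qB-4G\in|2L'|$ is strictly larger than $B$. The bundle $L$ is big because $M$ is, so $L'$ is big. Having square zero, $L'$ is not nef. It is a counterexample of larger degree, which is a contradiction.
\end{proof}

\subsection{The spectral cover}

\begin{lemma}\label{lemma: numerical}
Let $E$ be a rank two bundle with vanishing Chern classes, and let $L$ be a line bundle. Let $\phi\colon E\to E\otimes L$ be traceless and nonvanishing in codimension one, with $\phi^2=b\neq0$. If $b$ is the square of a section of $L$, assume that both eigensheaves have degree at most zero. Then $L\cdot L\geq0$.
\end{lemma}
\begin{proof}
Restrict to a general surface, which keeps the cover $\lambda^2=b$ irreducible if it was so. Let $\rho\colon Y\to X$ be the identity if $b$ is a square. Otherwise let it be the minimal resolution of the normalization of this cover.

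Let $M_\pm\subset\rho^*E$ be the eigensheaves, and put $\xi_\pm=\rho^*c_1(E)-2M_\pm$. By the Hodge index theorem, $4c_2(E)-c_1(E)^2=c_1(E)^2\leq0$. Computing $c_2$ from $M_\pm$ gives $\xi_\pm^2\geq0$.

The map $\phi+\lambda$ sends $\rho^*E/M_-$ to $M_+\otimes\rho^*L$, and it vanishes only over the finitely many zeros of $\phi$. So
\[
\xi_++\xi_-=2(\rho^*L-Z)
\]
with $Z$ exceptional. We have $\xi_\pm\cdot\rho^*H\geq0$. This is the hypothesis if $b$ is a square. Otherwise it holds because the two numbers are equal and $2L$ is effective. Thus $\xi_+$, $\xi_-$ and their sum lie in the closed positive cone, and $(\rho^*L)^2\geq-Z^2\geq0$.
\end{proof}

We write $\hig_s$ and $\con_s$ for the categories attached to the polynomial $\lambda^2-s$.

\begin{prop}\label{prop: spectral}
Assume that $p\geq5$, that $s\neq0$, and that $\hig_s$ or $\con_s$ is nonempty. Then there is a line bundle $L\subset\Omega$ with the following properties.
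\begin{enumerate}
\item $s$ comes from a section $b\in H^0(L^2)$ whose divisor is of fiber type.
\item The Higgs field of every object of $\hig_s$ takes values in $L$.
\item The $p$-curvature of every object of $\con_s$ takes values in $\Fr^*L$.
\end{enumerate}
\end{prop}
\begin{proof}
Commuting traceless $2\times2$ matrices over $k(X)$ are proportional. So $s\in H^0(N^2)$ for a saturated line bundle $N\subset\Omega$, and the fields in question take values in $N$ or in $\Fr^*N$. Call a line bundle $L\subseteq N$ \emph{admissible} if it satisfies (1).

For an object of $\hig_s$, let $Z$ be the divisor of zeros of its Higgs field. For an object of $\con_s$, the coefficients of the $p$-curvature generate an ideal stable under derivations, so its divisor of zeros has the form $pZ$. Moreover, the eigensheaves of the $p$-curvature, when they are defined over $X$, are preserved by the connection. In both cases, Lemma \ref{lemma: numerical} and Proposition \ref{prop: nef} show that $N(-Z)$ is admissible.

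It remains to show that there is a largest admissible bundle. Let $L_1,L_2$ be admissible, with divisors $B_1,B_2$. The smallest line bundle in $N$ containing both has divisor $B_+=\max(B_1,B_2)$. Put $B_-=\min(B_1,B_2)$. Then
\[
B_+^2+B_-^2=B_1^2+B_2^2+2(B_1-B_-)\cdot(B_2-B_-)\geq0 .
\]
We have $B_-^2\leq0$ by the Hodge index theorem. So $B_+^2\geq0$, and Proposition \ref{prop: nef} applies. There are only finitely many admissible bundles, so one of them is largest.
\end{proof}

\section{Fibrations of liftable varieties}\label{sec: fibration}

In this section $p\geq11$. Let $f\colon X\to C$ be a morphism to a smooth projective curve of genus $g$, with $f_*\cO_X=\cO_C$. We assume neither that $f$ lifts nor that its generic fiber $X_\eta$ is smooth. Put $K=k(C)$. Since $K$ is algebraically closed in $k(X)$, the space $\Omega_K$ of rational one-forms on $C$ embeds in $H^0(X_\eta,\Omega)$.

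\subsection{Local invariants of a fiber}
Fix $x\in C$ and a uniformizer $t$ at $x$. Let $F=f^*x$, and let $m$ be the greatest common divisor of its multiplicities. The fiber is \emph{multiple} if $m>1$.

\begin{lemma}\label{lemma: tame}
Let $M$ be a line bundle near $F$ that is trivial on $F_{\red}$. If $M^l$ is trivial near $F$ for some $l$ prime to $p$, then so is $M$. In particular, if $c\in\frac1m\bZ$ and $\cO(cF)$ is trivial on $F_{\red}$, then $c\in\bZ[1/p]$.
\end{lemma}
\begin{proof}
The $\mu_l$-torsor defined by $M$ is trivial on $F_{\red}$. By proper base change it is trivial over $\widehat\cO_{C,x}$. So $f^*f_*M\to M$ is an isomorphism near $F$. For the last assertion, note that $\cO(cF)$ is trivial near $F$ only if $c\in\bZ$, because $f_*\cO(cF)=\cO(\lfloor c\rfloor x)$.
\end{proof}

\begin{defn}
Let $r_x$ be the largest $r\in\frac1m\bZ$ such that $\dlog t$ lies in $\Omega(-rF)$ near $F$. Let $T_x$ be the largest positive $T\in\frac1m\bZ$ such that $\cO(cF)$ is trivial on $TF$ for some $c\in\frac1m\bZ\setminus\bZ$. If there is no such $T$, put $T_x=0$.
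\end{defn}

The number $T_x$ is finite by the theorem on formal functions. It measures how wild the fiber is. Clearly $r_x\geq-1/m$, and $r_x=-1$ for almost all $x$.

\begin{lemma}\label{lemma: wild}
\begin{enumerate}
\item Let $c\in\frac1m\bZ$. Every global section of $\cO(*F)/\cO(-cF)$ agrees with an element of $K$ modulo $\cO(-(c-T_x)F)$.
\item If $T_x>0$, then $r_x\geq(p-2)T_x$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By Lemma \ref{lemma: leading}, a nonzero section trivializes some $\cO(-c_0F)$ on $(c-c_0)F$. If $c_0\notin\bZ$, then $c_0\geq c-T_x$ and we are done. If $c_0\in\bZ$, subtracting a constant multiple of $t^{c_0}$ increases $c_0$, and we repeat.

(2) By Lemma \ref{lemma: tame}, $\cO(-F/p)$ has a trivialization $u$ on $T_xF$. Then $u^p$ generates $\cO(-F)$ and is well defined modulo $\cO(-(1+pT_x)F)$. By (1), it agrees with a uniformizer $t'$ modulo $\cO(-(1+(p-1)T_x)F)$. Differentiating, we find that $dt'$ lies in $\Omega(-(1+(p-1)T_x)F+F_{\red})$. Finally $F_{\red}\leq T_xF$.
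\end{proof}

\subsection{One-forms with zeros along fibers}
Put $T=\sum_xT_x\,x$ and $\tau=\sum_x\lceil2T_x\rceil$. By a \emph{type} we mean a $\bQ$-divisor $E$ on $C$ such that $f^*E$ is integral.

\begin{prop}\label{prop: fibration}
Let $E$ be a type, and let $0\neq w\in H^0(X,\Omega(-f^*E))$. Assume that $E_B=2E+\on{div}(t_0)$ is effective and nonzero for some $t_0\in K^\times$. Assume also that there is a point $x_0$ with $T_{x_0}\geq\frac14$ or $E_B\geq x_0$. Then $w\in\Omega_K$, and $r_x\leq0$ and $T_x=0$ for all $x$.
\end{prop}

For the proof, consider the following spaces, where all differentials are taken over $k$:
\[
\fA=H^1(X_\eta,\cO),\qquad\fB=H^0(X_\eta,\Omega)/\Omega_K,\qquad\fD=H^1_{\dR}(X_\eta)/\on{im}\Omega_K .
\]
We say that an element of $\fA$, $\fB$ or $\fD$ \emph{has type $E$} if, in a neighborhood of each fiber, it is represented by a class in
\[
H^1(\cO(-f^*E)),\qquad H^0(\Omega(-f^*E))\qquad\text{or}\qquad H^1_{\dR}(\cO(-pf^*E)),
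\]
respectively. Let $\mathcal V$ be the saturation of $\Omega^1_C$ in $f_*\Omega$. A nonzero element of $\fA$ or $\fB$ of type $E$ embeds $\cO_C(\lfloor E\rfloor)$ in $R^1f_*\cO/\text{torsion}$ or in $f_*\Omega/\mathcal V$. Hence the degrees of such types are bounded above.

\begin{lemma}\label{lemma: flow}
\begin{enumerate}
\item Suppose that a class in $H^1_{\dR}(\cO(-pf^*E))$, defined near the fiber $F$ over $x$, is represented on $X_\eta$ by a closed form $\alpha$. Then $\alpha+dh$ lies in $\Omega(-f^*(pE-2T))$ near $F$, for some $h\in K$.
\item If $\fD$ has a nonzero element of type $E$ with $\deg E>0$, then $\fB$ has a nonzero element of type $qE-2T$, for some power $q\geq p$ of $p$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Represent the class by a \v Cech cocycle $(e_{ij},\zeta_i)$. After shrinking the neighborhood, $e_{ij}=u_j-u_i$ and $\alpha=\zeta_i-du_i$, where the $u_i$ have poles only along $F$. Lemma \ref{lemma: wild}(1) gives $h\in K$ with $u_i-h\in\cO(-pf^*E+T_xF)$. Now $\alpha+dh=\zeta_i-d(u_i-h)$. If $T_x>0$, differentiation adds at most the polar divisor $F_{\red}\leq T_xF$. If $T_x=0$, it adds none, because $pf^*E$ is divisible by $p$.

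(2) If the element maps to zero in $\fA$, it is represented by a form $\alpha\notin\Omega_K$, and (1) gives the claim with $q=p$. Otherwise its image $\xi\in\fA$ is nonzero of type $pE$.

We claim that $\Fr(\xi)$ is nonzero in $\fD$. Indeed, if it were the class of some $\alpha\in\Omega_K$, then $\Ca\alpha=0$. So $\alpha\in dK$, and $\xi=0$ by \eqref{eqn: DI}. Thus $\fD$ has a nonzero element of type $pE$, and we repeat. The process stops, because types in $\fA$ have bounded degree.
\end{proof}

\begin{lemma}\label{lemma: bound}
Suppose that $\fB$ has a nonzero element of type $E$. Then $\deg\lfloor E\rfloor\leq2g+2+\tau$. If $g\leq1$ and $\tau\leq2$, then $\deg\lfloor E\rfloor\leq2$.
\end{lemma}
\begin{proof}
We show that $\deg\lfloor E\rfloor\leq2e$ for every integer $e\geq\max(1,g-1)$ with $(p-2)e\geq\tau+3$. The lemma follows by taking $e=g+1+\lfloor\tau/2\rfloor$ and $e=1$.

Suppose that $0\neq\beta\in\fB$ has type $E$ with $\deg\lfloor E\rfloor\geq2e+1$. Choose an integral divisor $E'$ of degree $e$ with $h^0(E')=e+1-g$. For $h\in H^0(\lfloor E\rfloor-E')$, the element $h\beta$ has type $E'$. The obstruction to lifting it to $H^0(X,\Omega(-f^*E'))$ lies in $H^1(\mathcal V(-E'))$. We have
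\[
h^1(\mathcal V(-E'))\leq h^0(E')<h^0(\lfloor E\rfloor-E') .
\]
So there is $\zeta\in H^0(X,\Omega(-f^*E'))$ with $\zeta\notin\Omega_K$.

The class $\Phi(\zeta)$ has type $E'$, and it is nonzero in $\fD$ because $\Ca\Phi(\zeta)=\zeta$. By Lemma \ref{lemma: flow}(2), $\fB$ has a nonzero element of a type $E''$ with $\deg\lfloor E''\rfloor\geq pe-\tau\geq2(e+1)+1$. Repeating the argument with $e+1,e+2,\dots$ contradicts boundedness.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: fibration}]
\emph{Step 1: $\Phi$ maps $\Omega_K$ to zero in $\fD$.} By $p$-linearity, it suffices to check this for one nonzero form. Put
\[
\nu_x=\begin{cases}
3&\text{if }T_x\geq\frac14,\\
1&\text{if }0<T_x<\frac14,\\
\frac12&\text{if $T_x=0$ and the fiber is multiple},\\
0&\text{otherwise},
\end{cases}
\qquad\chi=2g-2+\sum_x\nu_x .
\]

Suppose $\chi>0$. A nonzero $\omega\in\Omega_K$ is a global section of $\Omega(-f^*E_f)$, where $E_f=\on{div}(\omega)+\sum_x(1+r_x)x$. Lemma \ref{lemma: wild}(2) and the bound $r_x\geq-1/m$ give, in each of the four cases and for every power $q\geq p$ of $p$,
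\[
1+r_x\geq\nu_x,\qquad\lfloor q(1+r_x)-2T_x\rfloor\geq(q-1)\nu_x+\lceil2T_x\rceil .
\]
Hence $\deg E_f>0$. Since $\chi\geq\frac12$ and $q\geq11$, we also get
\[
\deg\lfloor qE_f-2T\rfloor\geq(q-1)\chi+2g-2+\tau\geq2g+3+\tau .
\]
By Lemmas \ref{lemma: flow}(2) and \ref{lemma: bound}, $\Phi(\omega)=0$ in $\fD$.

Suppose $\chi\leq0$. Then $g\leq1$, $\sum\nu_x\leq2$, every $T_x$ is less than $\frac14$, and $\tau\leq2$. By hypothesis, $E_B\geq x_0$. Put $E^\flat=\frac12(\lfloor E_B\rfloor-\on{div}t_0)\leq E$. This divisor is half-integral, it is integral away from the multiple fibers, and it has degree at least $\frac12$. So
\[
\deg\lfloor qE-2T\rfloor\geq q\deg E^\flat-\sum_x\nu_x\geq\frac{11}2-2>2 .
\]
The same two lemmas give $\Phi(w)=0$ in $\fD$. Then $w=\Ca\Phi(w)$ lies in $\Omega_K$, and it is the required form.

\emph{Step 2: $r_x\leq0$ and $T_x=0$.} Suppose $r=r_x>0$. Near the fiber $F$ over $x$, we have the class $\Phi(\dlog t)\in H^1_{\dR}(\cO(-prF))$. By Step 1 and Lemma \ref{lemma: flow}(1), it is represented on $X_\eta$ by some $\alpha\in\Omega_K$ that lies in $\Omega(-(pr-2T_x)F)$ near $F$.

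As $\Ca\alpha=\dlog t$, the form $\alpha$ has a pole at $x$. So $\dlog t$ is a multiple of $\alpha$ by a function regular at $x$, and $pr-2T_x\leq r$. This contradicts $T_x\leq r/(p-2)$. Hence $r_x\leq0$, and then $T_x=0$ by Lemma \ref{lemma: wild}(2).

\emph{Step 3: $w\in\Omega_K$.} By Step 1, $\Phi$ induces a map $\fB\to\fD$. It preserves types, and $\Ca$ induces a left inverse. If $w\notin\Omega_K$, then repeated use of Lemma \ref{lemma: flow}(2), with $T=0$, gives nonzero elements of $\fB$ of type $qE$ for arbitrarily large $q$. This is impossible, since $\deg E>0$.
\end{proof}

\section{Non-abelian Hodge correspondence for semistable rank two connections}\label{sec: main}

\subsection{Very good splittings}
Let $w\colon L\to\Omega$ be nonzero, and let $0\neq b\in H^0(L^2)$ have divisor $B$ of fiber type. Let $\cB=\cO\oplus L^{-1}$ be the algebra defined by $b$, let $\widetilde\cB$ be its normalization, and let $K'$ be its generic stalk. Then $K'$ is an \'etale quadratic $k(X)$-algebra. We call functions and forms \emph{odd} if they are anti-invariant under its involution.

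If $y$ is a local generator of $L^{-1}$, we identify $L^{-j}$ with $y^j\cO\subset K'$ for odd $j$. Then $\Fr^*\cB$ becomes the subalgebra $\cB^{\Fr}=\cO\oplus L^{-p}$ of $\cB$, and its canonical connection is $d$. The map $w$ becomes the tautological odd form $\theta\in H^0(L^{-1}\otimes\Omega)$. The following terminology is adapted from \cite{dCGZ}.

\begin{defn}\label{defn: splitting}
A very good splitting consists of a closed form $\alpha\in K'\otimes\Omega$ with $\alpha-\Ca\alpha=\theta$, an open cover $\{U_i\}$ of $X$, and units $u_i\in\widetilde\cB(U_i)^\times$, such that
\[
u_i/u_j\in(\cB^{\Fr})^\times,\qquad\alpha+\dlog u_i\in\cB^{\Fr}\otimes\Omega .
\]
\end{defn}

\begin{prop}\label{prop: splitting}
If $p\geq11$, a very good splitting exists.
\end{prop}
\begin{proof}
Let $J=L^{-1}(\lceil B/2\rceil-B_{\red})$. This is the sheaf of odd functions whose square is regular and vanishes on $B_{\red}$.

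\emph{Case 1: every global section of $J/L^{-p}$ lies in $L^{-1}(-B_{\red})/L^{-p}$.} This includes the case $B=0$. Let $\mathcal W$ be the space of pairs $(\alpha,v)$, where $\alpha$ is a closed odd rational form and $v\in H^0(J/L^{-p})$, such that
\[
\alpha+dv_i\in L^{-p}\otimes\Omega
\]
for local lifts $v_i$ of $v$. The cocycles $(v_j-v_i,\alpha+dv_i)$ give every class in the kernel of $H^1_{\dR}(L^{-p})\to H^1(J)$. This map factors through $H^1(L^{-1})\to H^1(J)$. The latter has rank $h^1(L^{-1})-h^0(J/L^{-1})$, because either $H^0(J)=0$ or $B=0$. So \eqref{eqn: DI} gives
\[
\dim\mathcal W\geq h^0(L^{-1}\otimes\Omega)+h^0(J/L^{-1}) .
\]

Suppose $(0,v)\in\mathcal W$. Locally $v_i=y^ph$ with $dh$ regular, so $h$ is a $p$-th power modulo $\cO$. Thus $v$ is the $p$-th power of a section of $J/L^{-1}$. It follows that the space $\mathcal W'$ of forms $\alpha$ that occur in $\mathcal W$ has dimension at least $h^0(L^{-1}\otimes\Omega)$.

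For any $(\alpha,v)\in\mathcal W$, our assumption lets us write $v_i=hy$ with $h$ vanishing on $B_{\red}$. The form $\dlog y$ has at most simple poles, along $B_{\red}$. Therefore
\begin{equation}\label{eqn: small}
dv_i\in L^{-1}\otimes\Omega,\qquad v_i^{p-1}dv_i\in L^{-p}\otimes\Omega .
\end{equation}
So $\mathcal W'\subseteq H^0(L^{-1}\otimes\Omega)$, and equality holds by dimension. This space is stable under $\Ca$, because $\Ca\alpha=\Ca(\alpha+dv_i)$. Hence there is $(\alpha,v)\in\mathcal W$ with $\alpha-\Ca\alpha=\theta$.

Near $B$ put $u_i=\sum_{j<p}v_i^j/j!$, and on $X\setminus B$ take the unit $1$. The truncated exponential is additive modulo $y^p\cB\subset\cB^{\Fr}$, which gives the first condition of Definition \ref{defn: splitting}. The second follows from \eqref{eqn: small} and the identity $\dlog u_i=dv_i+u_i^{-1}v_i^{p-1}dv_i$.

\emph{Case 2: some global section of $J/L^{-p}$ does not lie in $L^{-1}(-B_{\red})/L^{-p}$.} We apply Lemma \ref{lemma: leading} with $M=L^{-p}$. It gives a connected component $B_0$ of $B$ and a number $0<c\leq\frac12$ such that $B''=(\frac p2-c)B_0$ is integral and $L^{-p}(B'')$ is trivial on $B''$. Put $B'=2cB_0\leq B$. Near $B_0$, the square of $L^{-p}(B'')$ is $\cO(-B')$. So
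\begin{equation}\label{eqn: Ueda}
\cO(B')\text{ is trivial on }B''\geq\tfrac{p-1}2B' .
\end{equation}

We first produce a fibration. By \eqref{eqn: Ueda}, the sheaf $\cO(B')/\cO$ has a nowhere vanishing section $z$. Its coboundary in $H^1(X,\cO)$ is killed by a monic polynomial in Frobenius. So a monic additive polynomial in $z$ lifts to a section of some $\cO(p^eB')$ that does not vanish on $B'$. This gives a base point free pencil. Let $f\colon X\to C$ be its Stein factorization.

Then $B'=d\,f^*x_0$ for a point $x_0$ and a rational number $d>0$. The rest of $B$ is disjoint from this fiber, so it is vertical. By Zariski's lemma, $B=f^*E_B$ for an effective $\bQ$-divisor $E_B$.

By Lemma \ref{lemma: tame}, the denominator of $d$ is a power $p^l$. The bundle $L^{-p}(B'')^{\otimes p^l}$ has trivial square near $B_0$, so it is trivial there by the same lemma. Since $L^2$ is trivial on $X_\eta$, it follows that $L$ is trivial on $X_\eta$. By Zariski's lemma again, we may identify $L$ with $\cO(f^*E)$ for a type $E$. Then $b$ becomes a function $t_0\in K$, and $E_B=2E+\on{div}(t_0)$.

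If $l=0$, then $E_B\geq x_0$. If $l>0$, we raise \eqref{eqn: Ueda} to the power $p^{l-1}$ and find
\[
T_{x_0}\geq p^{l-1}\cdot\frac{p-1}2\,d\geq\frac{p-1}{2p}\geq\frac14 .
\]
So Proposition \ref{prop: fibration} applies. It shows that $\theta=\sqrt{t_0}\,w$ is a rational form on the normalized, possibly disconnected, double cover $\widetilde C\to C$ defined by $\sqrt{t_0}$. It also shows that $r_x\leq0$ for all $x$.

For $x\in\on{supp}E_B$, write $\theta=h\dlog t$. Near the fiber, $\theta$ lies in $L^{-1}\otimes\Omega$. Since $r_x\leq0$, the function $h$ lies in $L^{-1}$ there. In particular $h$ vanishes above $x$, and $\theta$ is regular on $\widetilde C$ above $x$.

Consider the odd rational forms on $\widetilde C$ that are regular above $\on{supp}E_B$ and pull back to sections of $\cB\otimes\Omega$ on $X\setminus B$. They form a finite dimensional $\Ca$-stable space containing $\theta$. So this space contains a form $\alpha$ with $\alpha-\Ca\alpha=\theta$. On the completion of $\widetilde C$ above $x\in\on{supp}E_B$, another solution is
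\[
\alpha_x=-\sum_{i\geq1}h^{p^i}\dlog t .
\]
Each term $h^{p^i-1}\theta$ lies in $L^{-p}\otimes\Omega$. The difference $\alpha_x-\alpha$ is regular and fixed by $\Ca$, so it is $\dlog$ of a formal unit. Approximate that unit closely by an algebraic unit $u_x$. Then $\alpha+\dlog u_x\in\cB^{\Fr}\otimes\Omega$ near the fiber over $x$. The $u_x$, together with the unit $1$ on $X\setminus B$, form a very good splitting.
\end{proof}

\subsection{Proof of the main theorem}
\begin{proof}[Proof of Theorem \ref{thm: main}]
All global one-forms on $X$ are closed, so $1-\Ca$ is surjective on $H^0(\Omega)$. By \eqref{eqn: pcurv}, we can twist both sides by rank one objects on $\cO_X$ and assume that $a$ is the polynomial $\lambda^2-s$.

If $s=0$, all objects are nilpotent of level at most one, and we use the inverse Cartier transform \cite[Theorem 2.8]{OV}. It is an exact equivalence between nilpotent Higgs sheaves and nilpotent connections of level less than $p$, and it equals $\Fr^*$ on sheaves with zero Higgs field. It therefore matches subobjects and acts as $\Fr^*$ on Chern classes. This proves the theorem for $s=0$.

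Let $s\neq0$. We may assume that one of the two categories is nonempty. Take $L$ from Proposition \ref{prop: spectral}, and a very good splitting from Proposition \ref{prop: splitting}. The sheaves $u_i\cB^{\Fr}\subset K'$ glue to an invertible $\cB^{\Fr}$-module $\cN$. It is preserved by $d+\alpha$, whose $p$-curvature is $\Fr^*\theta$.

A coherent $\cB$-module $\mathcal E$ is a Higgs sheaf, with Higgs field $\theta$. Consider the functor
\[
\mathcal E\longmapsto V=\Fr^*\mathcal E\otimes_{\cB^{\Fr}}\cN ,
\]
where $V$ has the tensor product connection. By Cartier descent, it is an equivalence onto the category of coherent $\cB^{\Fr}$-modules with a compatible flat connection of $p$-curvature $\Fr^*\theta$. The inverse takes horizontal sections of $V\otimes\cN^{-1}$. Both functors preserve local freeness over $\cO_X$ and the generic ranks over $K'$.

By Proposition \ref{prop: spectral}, and because the $p$-curvature is horizontal, $\hig_s$ and $\con_s$ are full subcategories of the source and the target. For their objects, the invariant saturated subsheaves are exactly the saturated subobjects in these module categories.

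Finally, $\cN$ becomes trivial on $\on{Spec}\widetilde\cB$, so it is numerically trivial. Tensoring with it does not change Euler characteristics \cite{Kle}. Hence $\chi(V\otimes M)=\chi(\Fr^*\mathcal E\otimes M)$ for all line bundles $M$ on $X$. By Riemann--Roch,
\[
c_1(V)H^{n-1}=p\,c_1(\mathcal E)H^{n-1},\qquad\on{ch}_2(V)H^{n-2}=p^2\on{ch}_2(\mathcal E)H^{n-2} .
\]
These equalities hold for all subobjects as well. So the equivalence respects vanishing of Chern classes, semistability and stability, in both directions.
\end{proof}

\section{Failure of the correspondence for nonvanishing Chern classes}\label{sec: counter}

In this section $p$ is any odd prime, and $W=W(k)$.

\subsection{An obstruction at the generic point}
A one-form $\theta$ is \emph{indefinitely closed} if $\theta,\Ca\theta,\Ca^2\theta,\dots$ are all closed. The following lemma is in the spirit of \cite{Zha}.

\begin{lemma}\label{lemma: finite}
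Let $\theta$ be a global one-form on a smooth projective variety $Y$, and assume that it is not indefinitely closed. Then only finitely many $c\in k$ satisfy $c\theta=\alpha-\Ca\alpha$ for some closed rational form $\alpha$.
\end{lemma}
\begin{proof}
For such an $\alpha$, the connection $d+\alpha$ on $k(Y)$ has regular $p$-curvature. So the $\mathcal D_Y$-submodule generated by $1$ is coherent, and its double dual is a line bundle with flat connection. The group $\on{Pic}(Y)/p$ is finite. A flat connection on a $p$-th power differs from the canonical one by a regular closed form. Taking differences, we are reduced to the case where $\alpha$ is regular.

Put $Z_0=H^0(\Omega^1_Y)$, and let $Z_{j+1}$ be the space of closed forms in $Z_0$ that $\Ca$ maps into $Z_j$. Let $\theta\in Z_i\setminus Z_{i+1}$. From $\Ca\alpha=\alpha-c\theta$ we get $\alpha\in Z_{i+1}$ by induction. Choose a linear projection $\on{pr}\colon Z_0\to Z_{i+1}$ that kills $\theta$. Then $\alpha=\on{pr}(\Ca\alpha)$, and this equation has finitely many solutions.
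\end{proof}

\subsection{Logarithmic forms on a supersingular K3 surface}
The supersingular locus of principally polarized abelian surfaces is a curve with finitely many superspecial points \cite{KO}. So there is a genus two curve $y^2=h(x)$ whose Jacobian is supersingular but not superspecial. By Ogus \cite{Ogu}, its Kummer surface $S$ has Picard number $22$ and Artin invariant $2$. Moreover, the kernel $N_0$ of
\[
c_1\colon\on{Pic}(S)\otimes k\to H^2_{\dR}(S)
\]
has dimension $2$ and contains no nonzero $\bF_p$-rational vector.

The equation $z^2=h(x_1)h(x_2)$ makes $S$ birational to a double cover of $\on{Sym}^2\mathbb P^1=\mathbb P^2$, branched along six lines with no triple point. Let $P$ be the blowup of the $15$ double points. We get a double cover $\pi\colon S\to P$ with $\pi_*\cO_S=\cO_P\oplus\omega_P$. Let $\iota$ be its involution. The ramification curve $R$ consists of six disjoint $(-2)$-curves. Let $I$ be its ideal, and put $\Lambda=H^0(I/I^2)\cong k^{18}$.

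Let $M_1,\dots,M_6$ be a basis of the anti-invariant part of $\on{Pic}(S)$. The intersection form is nondegenerate on the invariant part of $\on{Pic}(S)\otimes k$, so $N_0$ lies in the span $k^6$ of the $M_j$. Let $N\supseteq N_0$ be the kernel of $c_1\colon k^6\to H^1(\Omega^1_S)$.

Contracting $R$ gives a projective surface with six nodes. The $M_j$ have degree zero on the components of $R$, so they descend to it \cite{Art}. Fix an $\iota$-invariant ample bundle $M_0$ on this surface, such that sections of each $M_j\otimes M_0$ have arbitrary $1$-jets at the nodes and at any two further points.

Let $s_j$ be sections of $M_j\otimes M_0$, with divisors $\Gamma_j\subset S$. We call $(s_j)$ \emph{good} if the twelve curves $\Gamma_j,\iota\Gamma_j$ are smooth, irreducible and disjoint from $R$, and their sum $\Gamma$ has simple normal crossings. The involution acts freely off $R$. So by the usual Bertini count, a general tuple with prescribed nonvanishing $1$-jets at the nodes is good. For a good tuple, $\Delta=\pi(\Gamma)$ is a nodal curve with normalization $\coprod\Gamma_j$.

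Since $H^0(\Omega_S^1)=0$, taking residues along the $\Gamma_j$ identifies the anti-invariant part of $H^0(\Omega^1_S(\log\Gamma))$ with $N$. Write $\theta_b$ for the form with residue vector $b$.

\begin{lemma}\label{lemma: notindef}
For $0\neq b\in N_0$, the form $\theta_b$ is closed but not indefinitely closed.
\end{lemma}
\begin{proof}
The residues are constant, so $d\theta_b$ is regular. Its de Rham class is $\pm2\sum b_jc_1(M_j)$, and $H^0(\Omega_S^2)$ injects into $H^2_{\dR}(S)$. So $\theta_b$ is closed exactly when $b\in N_0$.

The operator $\Ca$ takes $p$-th roots of residues. If $\theta_b$ were indefinitely closed, then $N_0$ would contain a nonzero Frobenius stable subspace. Such a subspace contains a nonzero $\bF_p$-rational vector.
\end{proof}

An anti-invariant form restricts along $R$ to a section of $I/I^2$. This defines a linear map $\ell\colon N\to\Lambda$. The form $\theta_b$ lies in $\pi^*\Omega^1_P(\log\Delta)$ exactly when $\ell(b)=0$. By Serre duality,
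\begin{equation}\label{eqn: obs}
H^2(\cT_P(-\log\Delta))^\vee=H^0(\Omega^1_P(\log\Delta)\otimes\omega_P)=\ker\ell .
\end{equation}

Now replace $s_j$ by $s_j'$, where $s_j'/s_j\equiv1+\mu_j$ modulo $I^2$ and $\mu_j\in\Lambda$. This adds $\sum_jb_j(1-\iota^*)\dlog(s_j'/s_j)$ to $\theta_b$. So it replaces $\ell$ by
\begin{equation}\label{eqn: change}
b\longmapsto\ell(b)+2\sum_jb_j\mu_j .
\end{equation}
Hence every linear map $N\to\Lambda$ arises from some good tuple.

\subsection{Lifting the pair}

\begin{prop}\label{prop: lift}
There are a good tuple and a vector $0\neq b\in N_0$ with $\ell(b)=0$, such that $(P,\Delta)$ lifts to a smooth projective $W$-scheme with a relative normal crossings divisor.
\end{prop}
\begin{proof}
We first lift to $W_2(k)$. Lifting the six lines gives a lifting of $S\to P$. Let $o_j\in H^2(\cO_S)\cong k$ be the obstruction to lifting $M_j\otimes M_0$ to it. This number does not depend on the $s_j$. As $\dim N_0=2$, we can choose $0\neq b\in N_0$ with $\sum b_jo_j=0$. We then choose a good tuple with $\ker\ell=kb$.

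Let $\cN_j$ be the normal bundle of $\Gamma_j$, and consider the sequence
\[
0\to\cT_P(-\log\Delta)\to\cT_P\to\bigoplus_j\pi_*\cN_j\to0 .
\]
The obstruction to lifting $(P,\Delta)$ is the coboundary of the obstructions to lifting the maps $\Gamma_j\to P$ to the chosen lifting of $P$. Since $\pi$ is \'etale along $\Gamma_j$, these are the classes $o_j\in H^1(\cN_j)\cong H^2(\cO_S)$. Under \eqref{eqn: obs}, the coboundary is dual to the residue map. So the obstruction is $\pm\sum b_jo_j=0$, and $(P,\Delta)$ lifts to $W_2(k)$.

We have $H^0(\cT_P)=0$, and the obstruction space is one dimensional. So the locally trivial deformations of $(P,\Delta)$ are pro-represented by a ring $W[[t_1,\dots,t_e]]/(\varphi)$, where $e=h^1(\cT_P(-\log\Delta))$ and $\varphi\in(p)+(t)^2$. The lifting to $W_2(k)$ shows that $p^2$ divides $\varphi(0)$. Let $Q$ be the quadratic part of $\varphi$ modulo $p$. We claim that $Q$ has rank at least two.

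Choose $\mu_j\in\Lambda$ with $\sum b_j\mu_j\notin\ell(N)$, and sections $\dot s_j$ with $\dot s_j/s_j\equiv\mu_j$ modulo $I^2$. The sections $s_j+\epsilon\dot s_j$ define a deformation of $(P,\Delta)$ over $k[[\epsilon]]$. Its tangent vector $v$ therefore satisfies $Q(v)=0$.

Let $\cT_v$ be the relative logarithmic tangent sheaf of this deformation over $k[\epsilon]=k[[\epsilon]]/\epsilon^2$. Apply \eqref{eqn: obs} and \eqref{eqn: change} over $k[\epsilon]$. They show that the dual of $H^2(\cT_v)$ is the kernel of the map $b'\mapsto\ell(b')+2\epsilon\sum b'_j\mu_j$ on $N\otimes k[\epsilon]$. This kernel is $\epsilon kb$, of length one. By the long exact sequence, the map
\[
H^1(\cT_v)\to H^1(\cT_P(-\log\Delta))
\]
is not surjective. So for some tangent vector $u$, the point $\epsilon v+\delta u$ does not solve $\varphi=0$ over $k[\epsilon,\delta]/(\epsilon^2,\delta^2)$. This says that $u$ and $v$ are not orthogonal for $Q$. As $Q(v)=0$, the claim follows.

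The series $p^{-2}\varphi(pt)$ has coefficients in $W$ that tend to zero. Its reduction is a polynomial of degree two with leading form $Q$. By the claim, the corresponding quadric is reduced, so it has a smooth $k$-point. Hensel's lemma gives a zero of $\varphi$ in $(pW)^e$. The resulting formal lifting is algebraizable, because $H^2(\cO_P)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: counter}}
Take $b$ and the lifting from Proposition \ref{prop: lift}, and put $\theta=\theta_b$. Then $s=\theta^2$ is a section of $\on{Sym}^2\Omega^1_P(\log\Delta)$. Blow up the nodes of $\Delta$ over $W$ and add the exceptional curves to the boundary. We obtain a simple normal crossings pair over $W$, whose special fiber we denote again by $(P,\Delta)$.

We remove the poles of $s$ by a construction of Godeaux--Serre type, as in \cite{KV}. Over $W$, take the fiber product of the $p$-th root stacks along the components of the boundary. It is a smooth tame stack, with tautological line bundles $\mathcal L_i$. Let $\mathcal Q$ be the projective bundle of $(\cO\oplus\bigoplus_i\mathcal L_i)^{\oplus3}$ over it.

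The coarse space of $\mathcal Q$ is projective over $W$, and its formation commutes with base change \cite{AOV}. Stabilizers are trivial where each block of three coordinates is nonzero. This is an open set whose complement has codimension three in the special fiber. On this open set the coarse space equals $\mathcal Q$ and is smooth over $W$.

Let $X$ be a general complete intersection surface of large degree in the special fiber. It lies in this open set, it is smooth and connected, and it is generically \'etale over $P$. Lifting its equations lifts it to $W$. Each component of $\Delta$ pulls back to $p$ times a divisor on $X$. Since $\dlog(z^pu)=\dlog u$, logarithmic forms on $P$ become regular on $X$. So $s\in H^0(X,\on{Sym}^2\Omega_X^1)$.

Let $Y$ be a smooth projective model of a compositum of $k(X)$ and $k(S)$ that maps to $X$. The form $\theta$ is regular on $Y$, because its square is. Since $k(Y)$ is separable over $k(S)$, Lemma \ref{lemma: notindef} shows that $\theta$ is closed but not indefinitely closed on $Y$. All global one-forms on $X$ are closed, hence indefinitely closed. So $Y\to X$ has degree two, which proves (1).

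Let $L\subset\Omega^1_X$ be the saturated line bundle with $s\in H^0(L^2)$. The bundle $\cO\oplus L^{-1}$, with the Higgs field $\left(\begin{smallmatrix}0&s\\1&0\end{smallmatrix}\right)$, has characteristic polynomial $\lambda^2-s$. This polynomial is irreducible, so the Higgs bundle is stable. This proves (2).

Suppose that a flat connection on an open subset of $X$ has $p$-curvature with characteristic polynomial $\lambda^2-\Fr^*(c^2s)$, where $c\in k^\times$. Over $k(Y)$, the eigenline for $\Fr^*(c\theta)$ is preserved by the connection. By \eqref{eqn: pcurv}, $c\theta=\alpha-\Ca\alpha$ for a closed rational form $\alpha$. Lemma \ref{lemma: finite} allows only finitely many such $c$. Replacing $\theta$ by a general multiple gives (3).

Finally, the same Higgs field can be written on $(P,\Delta)$, with $L\subset\Omega^1_P(\log\Delta)$. A corresponding connection on an open subset of $P$ would pull back to an open subset of $X$. This proves the logarithmic statement. \qed

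\end{document}
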